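\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Stability Conditions from Elliptic K3 Surfaces and Open Gromov-Witten Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

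Bridgeland \cite{Br1} introduced stability conditions to give a mathematical meaning to BPS branes. In a Calabi-Yau category of dimension three, the semistable objects are counted by generalized Donaldson-Thomas invariants \cite{JS}\cite{KS1}. The wall-crossing formula for these invariants also governs a count in which no category appears. Let $X\to B$ be an elliptic K3 surface with $24$ nodal fibres and holomorphic $2$-form $\Omega$. For a smooth fibre $L_u$ and $\gamma\in H_2(X,L_u)$, Lin \cite{L1} defined an open Gromov-Witten invariant $\tilde\Omega^{Floer}(\gamma;u)$ and a tropical count $\tilde\Omega^{trop}(\gamma;u)$. He later proved that they agree \cite{L2}. Already in \cite{L1} the tropical numbers are named after Donaldson and Thomas, and it is suggested that $B$ should be viewed inside a stability manifold. Kontsevich-Soibelman \cite[Section 1.2]{KS2} conjectured this for the integrable systems of non-compact Calabi-Yau threefolds: the base should parametrize stability conditions, and the categorical and tropical invariants should coincide.

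In this paper we establish this picture for K3 surfaces. One category serves for all $X$. It is the derived category $\cC$ of sheaves on a projective Calabi-Yau threefold that are supported on a type II degenerate K3 fibre (Section \ref{s:cat}). Let $B_0\subset B$ parametrize the smooth fibres, let $\tilde B_0$ be its universal cover, and let $\Gamma\subset H_2(X,L_u)$ be the rank $22$ lattice spanned by the Lefschetz thimbles.

\begin{thm}(=Theorem \ref{main})
For every elliptic K3 surface with $24$ nodal fibres there are an isomorphism $\Gamma\cong K_0(\cC)$ and a holomorphic immersion $\sigma:\tilde B_0\to\Stab(\cC)$ whose central charge is $Z_\gamma(u)=\int_\gamma\Omega$. The monodromy around each singular fibre is a spherical twist. These maps extend holomorphically to the universal cover of the space of all Weierstrass models with $24$ nodal fibres and a marked smooth fibre.
\end{thm}

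\begin{thm}(=Theorem \ref{dt})
Let $\gamma\in\Gamma$ have nonzero boundary, of divisibility $n$, and let $u$ be off the walls of marginal stability of $\gamma$. Then the Donaldson-Thomas invariant of $\sigma(u)$ is
\[
\overline{DT}_{\sigma(u)}(\gamma)=(-1)^{n-1}\tilde\Omega^{trop}(\gamma;u)=(-1)^{n-1}\tilde\Omega^{Floer}(\gamma;u).
\]
\end{thm}
The second equality is Lin's theorem. When there are no strictly semistable objects, the number of holomorphic discs is the Euler characteristic of a moduli space of stable complexes (Corollary \ref{euler}).

The model for such results is the theorem of Bridgeland-Smith \cite{BS} on quadratic differentials, extended to differentials without poles by Haiden \cite{Ha}; see also \cite{HKS}. For local $\mathbb P^2$, Bayer-Macr\`i \cite{BM} lifted the periods to stability conditions, and the scattering diagrams were found in \cite{Bo}\cite{BDLP}. Local $\mathbb P^1\times\mathbb P^1$ is studied in \cite{LPR}, and smooth K3 fibres in \cite{T1}. None of these works covers an integrable system with compact total space. Our choice of $\cC$ is suggested by the mirror relation between type II degenerations and elliptic fibrations \cite{DHT}. We expect $\cC$ to be mirror to the conic bundle over $X$ that degenerates along $L_u$, but we neither prove nor use this.

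The proof does not estimate any periods. We allow central charges on the sphere that are not holomorphic, and these form a connected space. The attractor flow of Denef \cite{De}, which is the tool of \cite{KS2}\cite{L1}, shows that the support constant of a family of stability conditions over the whole sphere is automatically $1$. Such a family can therefore be deformed without obstruction. It remains to construct a single family. We glue it from two copies of the $\mathbb P^2$ picture of \cite{BM}\cite{Bo}, with $18$ flopping curves between them.

\section*{Outline of the Paper}
In Section 2 we review central charges and stability conditions. In Section 3 we prove the deformation theorem by the attractor flow. In Section 4 we construct the initial family and deduce the first theorem. In Section 5 we compare the invariants.

\section{Review of Central Charges and Stability Conditions}
\subsection{Central Charges on the Sphere}
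Let $B$ be a $2$-sphere, $\Delta\subset B$ a set of $24$ points called nodes, and $B_0=B\setminus\Delta$. Let $\Gamma_g$ be a local system of rank two lattices on $B_0$ with a unimodular skew form $\langle\,,\rangle$, which orients its fibres.

\begin{definition}
A definite form is a smooth closed $1$-form $\eta$ on $B_0$, with values in $\Hom(\Gamma_g,\C)$, such that:
\begin{enumerate}
\item For each tangent vector $w\ne0$, the map $v\mapsto\eta_v(w)$ is an orientation preserving isomorphism $\Gamma_g\otimes\R\to\C$.
\item Near each node there are a coordinate $z$ and a basis with $\langle v_1,v_2\rangle=1$ in which
\[
\eta=\re(f_1\varpi\,dz)+i\re(f_2\varpi\,dz),\qquad \varpi=\big(1,\tfrac1{2\pi i}\log z+f_0\big).
\]
Here the $f_j$ are holomorphic at $0$, and $\im(f_1\bar f_2)>0$.
\end{enumerate}
\end{definition}
We orient $B$ by the isomorphisms $\eta_v:T_uB\to\C$. An elliptic K3 surface with nodal fibres gives a definite form, by integrating $\Omega$ over cycles in the fibres.

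Consider $1$-chains with coefficients in $\Gamma_g$ and boundary at $u$, where a path with coefficient in $\Z v_1$ may end at a node. Their homology classes form a local system $\Gamma$ with a boundary map $\partial:\Gamma\to\Gamma_g$. It is generated by $24$ thimbles, subject to the two relations given by a loop around all the nodes. For a K3 surface it is the lattice of the introduction. Near a node, $e$ denotes the local thimble, so that $\partial e=v_1$. We put
\[
Z_\gamma(u)=\int_\gamma\eta,\qquad \|\gamma\|_u=\inf\sum_j\int_{c_j}|\eta_{v_j}|,
\]
where the infimum is over real chains $\sum v_j\otimes c_j$ representing $\gamma$. We call $|Z_\gamma(u)|$ the mass. We have $dZ_\gamma=\eta_{\partial\gamma}$ and $|Z_\gamma|\le\|\gamma\|_u$. If $\partial\gamma=0$, both numbers are independent of $u$. The function $Z_e$ is a coordinate at the node, and the radial path shows that $\|e\|_u=|Z_e(u)|$ near it.

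\begin{lem}\label{norm}
\begin{enumerate}
\item $\|\cdot\|_u$ is a norm, continuous in $u$. For each neighbourhood $U$ of $\Delta$ there is $\epsilon>0$ with the following property: if $0\neq\gamma\in\Gamma$ and $\|\gamma\|_u<\epsilon$, then $u\in U$ and $\gamma\in\Z e$.
\item For a smooth path $\eta^t$, $t\in[0,1]$, of definite forms with fixed coordinates $z$, there is $M$ such that $|\partial_tZ^t_\gamma(u)|\le M\|\gamma\|^t_u$ and $\|\gamma\|_u^t\le e^{M|t-t'|}\|\gamma\|^{t'}_u$ for all $\gamma,u$.
\end{enumerate}
\end{lem}
\begin{proof}
Every real functional on $\Gamma_u$ is the integral of a closed form vanishing near $\Delta\cup\{u\}$. If $u$ is near a node and the functional kills $e$, the form can be taken to vanish on a fixed disc containing both points. Such forms are bounded by a multiple of $|\eta|$, which gives (1). For (2), note that $|\partial_t\eta^t_v(w)|\le M|\eta^t_v(w)|$. This follows from compactness away from $\Delta$, and from the local form near $\Delta$.
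\end{proof}

The next lemma is an instance of automatic transversality \cite{HLS}.
\begin{lem}\label{conn}
Every definite form can be joined by a smooth path of definite forms to that of any given elliptic K3 surface with $24$ nodal fibres, after a suitable identification of the bases and local systems.
\end{lem}
\begin{proof}
By Moishezon's theorem \cite{Mo}, a factorization of the identity of $SL_2(\Z)$ into $24$ positive transvections is unique up to Hurwitz moves and conjugation. So we may identify the oriented bases and the local systems, and also the coordinates $z$ near the nodes.

At each point, $\re\eta$ and $\im\eta$ span a plane of $2\times 2$ matrices whose nonzero elements are invertible. Such a plane is the real part of a complex line $\mathcal L=T^{1,0*}_jB\otimes\C(1,\tau)$, for a unique positive complex structure $j$ and a unique $\tau$ in the upper half plane. The choices of $(j,\tau)$ at a point form a contractible set. We can therefore join the two given pairs by a path $(j_t,\tau_t)$ which near the nodes only changes $f_0$. Extend $\mathcal L_t$ over the nodes by the generator $\varpi\,dz$. It has degree $0$, since the holomorphic form is a nowhere vanishing section at one end of the path.

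For a section $f\,(1,\tau)\,d\zeta$ in a local holomorphic coordinate $\zeta$, the real part is closed exactly when $\partial_{\bar\zeta} f+c_1f+c_2\bar f=0$. The coefficients $c_1,c_2$ are smooth and vanish near the nodes. This is a real Cauchy-Riemann operator on $\mathcal L_t$, of index $2$. Zeros of solutions count positively, so a nonzero solution has no zero. Hence the kernel has dimension exactly $2$ and varies smoothly with $t$. Its positively oriented bases are the definite forms with the given $(j_t,\tau_t)$. The lemma follows since $GL_2^+(\R)$ is connected.
\end{proof}

\subsection{Stability Conditions}
Let $\cC$ be a triangulated category whose Grothendieck group $K$ is a lattice, and put $K^*=\Hom(K,\R)$. All stability conditions $\sigma=(Z,\cP)$ satisfy the support property $\|F\|\le C|Z(F)|$ for semistable $F$. We write
\[
Z=-\xi+ia,\qquad \cB_\sigma=\cP(\tfrac12,\tfrac32].
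\]
We use the following facts \cite{Br1}\cite[Section 9]{Br2}\cite{Ba}.
\begin{enumerate}
\item[(S1)] $\Stab(\cC)$ is Hausdorff and $\sigma\mapsto Z$ is a local homeomorphism. If $|W(F)|\le|Z(F)|/10$ for all semistable $F$, then the segment from $Z$ to $Z+W$ lifts, and phases move by less than $1/20$. So the lift of a segment continues as long as $C$ stays bounded.
\item[(S2)] $\cB_\sigma$ and $\cP(\frac12)$ are constant along paths with $\xi$ constant.
\item[(S3)] Semistability is a closed condition. Stability is open, and this holds uniformly for a set of objects of one primitive class.
\end{enumerate}
A connected component of a fibre of $\sigma\mapsto\xi$ is called a leaf. We say that $\xi$ is generic if it is injective on $K$.

\begin{lem}\label{convex}
Let $\sigma_0(\xi),\sigma_1(\xi)$ be continuous lifts of $-\xi+ia_0$ and $-\xi+ia_1$, for $\xi$ in an open subset of $K^*$. Suppose that they have the same heart $\cB$ for generic $\xi$. Then for every $\xi$ the segment from $a_0$ to $a_1$ lifts to a path from $\sigma_0(\xi)$ to $\sigma_1(\xi)$. In particular, $a$ maps each leaf homeomorphically onto an open convex set.
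\end{lem}
\begin{proof}
Let $F$ be $\sigma_0(\xi)$-stable with phase within a small $\delta$ of $\frac12$. It is $\sigma_0(\xi')$-stable of phase $\frac12$ for some nearby $\xi'\in\xi+\R a_0$. Arbitrarily close to $\xi'$ there are generic points where $F\in\cB$, and others where $F[1]\in\cB$. So $F$ is $\sigma_1(\xi')$-semistable of phase $\frac12$. It follows that $a_t(F)\ge c\|F\|$ for all $a_t$ on the segment, with $c>0$ independent of $F$.

Now let $F\in\cB$ be semistable at some point of a partial lift. Its $\sigma_0$-filtration gives a subobject $F_+$ with phases above $\frac32-\delta$, a quotient $F_-$ with phases below $\frac12+\delta$, and a middle part of norm at most $C\xi(F)$. We have $a_t(F_+)\le-c\|F_+\|$ and $a_t(F_-)\ge c\|F_-\|$. By semistability one of $F_\pm$ vanishes. Hence $\|F\|\le C'(\xi(F)+|a_t(F)|)$, and the whole segment lifts. For generic $\xi$ the endpoint has the heart and the central charge of $\sigma_1(\xi)$, so it equals $\sigma_1(\xi)$. The general case follows by continuity. For the last statement, perturb a path in the leaf to nearby $\xi$ and use (S2).
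\end{proof}

\begin{lem}\label{disc}
Let $W\in K^*$. If the disc $\{Z+cW: c\in\C,\ |c|<R\}$ lifts through $\sigma$, then $R|W(F)|\le|Z(F)|$ for all $\sigma$-semistable $F$.
\end{lem}
\begin{proof}
Rotate so that $F$ has phase $\frac12$, and take $c$ imaginary. By (S2), $F$ stays semistable, so its central charge does not vanish.
\end{proof}

\section{Attractor Flow and Deformation of Stability Conditions}
In this section $\cC$ is a Hom-finite, idempotent complete Calabi-Yau category of dimension three. We fix a definite form and an identification of $\Gamma$ with $K$ over $\tilde B_0$, under which $\langle\partial\gamma,\partial\gamma'\rangle$ is the Euler form $\chi(\gamma,\gamma')$. For a spherical object $S$, the twist \cite{ST} fits into a triangle
\begin{align}\label{twist}
\Hom^\bullet(S,F)\otimes S\to F\to T_SF .
\end{align}

\begin{definition}
A continuous lift $\sigma:\tilde B_0\to\Stab(\cC)$ of $Z$ is admissible if the following hold.
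\begin{enumerate}
\item[(A1)] There is a constant $C$, independent of $u$, with $\|F\|_u\le C|Z_F(u)|$ for all $\sigma(u)$-semistable $F$.
\item[(A2)] For each component of the preimage of a small punctured disc at a node, there is a spherical object $S$ of class $e$ which is stable there. The counterclockwise deck transformation acts on $\sigma$ by $T_S$.
\item[(A3)] No nonzero object is orthogonal to all these objects $S$.
\end{enumerate}
\end{definition}

\subsection{Descent along the Attractor Flow}
If $\partial\gamma\neq0$, a path is descending for $\gamma$ when $\arg Z_\gamma$ is constant on it and $|Z_\gamma|$ decreases. If $\partial\gamma=0$, every path is called descending. The limits $Z_\gamma(s)$ at the nodes $s$ form a countable set. A phase $\vartheta$ is generic if $e^{i\vartheta}\R$ contains none of the nonzero ones. We will use the following lemma twice.

\begin{lem}\label{descent}
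Let $\cQ$ be a nonempty set of pairs $(F,u)$, where $u\in\tilde B_0$ and $F$ is a symbol with a class in $K$. Assume the following.
\begin{enumerate}
\item $\|F\|_u\le C|Z_F(u)|$ on $\cQ$, and the infimum $m$ of the masses is positive.
\item $m$ is approached by pairs which have $\partial F=0$ or generic phase.
\item Along a descending path starting from $(F,u)\in\cQ$, either $F$ stays in $\cQ$, or there is a first point $u'$ at which it does not. At that point $[F]=\gamma_1+\dots+\gamma_k$ with $k\geq2$. The $Z_{\gamma_j}(u')$ all have the same argument, $0<\|\gamma_j\|_{u'}\le C|Z_{\gamma_j}(u')|$, and $\gamma_1=[F_1]$ for some $(F_1,u')\in\cQ$.
\end{enumerate}
Then some $F$ with $\partial F=0$ lies in $\cQ$ at all points outside the preimages of small discs around the nodes.
\end{lem}
\begin{proof}
Choose small concentric discs $U_s\Subset U_s'$ in the coordinates $Z_e$. Take a pair as in (2) with mass less than $m+\epsilon$, and let $\vartheta$ be its phase. Follow a descending path, and replace $F$ by $F_1$ at each splitting. The other summands have mass less than $\epsilon$. For small $\epsilon$, Lemma \ref{norm} shows that they are multiples of $e$ and that the splitting occurs on one of the arcs $I_s=\{u\in U_s:Z_e(u)\in e^{i\vartheta}\R\}$.

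If $\partial F=0$, we can reach every point outside the discs $U_s$ without meeting these arcs after the start. This gives the conclusion.

Suppose that $\partial F\ne0$. We have $|\eta_v(w)|\ge c|w|$ for all integral $v\neq0$, so the whole path has length $O(\epsilon)$. Thus it either misses all the $U_s$ and never splits, or stays in one $U_s'$. In the latter case there are only finitely many splittings, and the boundary class stays nonzero. Indeed, if $\chi(e,F)\ne0$, then $\im(e^{-i\vartheta}Z_e)$ is strictly monotone along the path, so there is at most one splitting. Otherwise $[F]=\beta+Ne$ with $\partial\beta=0$. A splitting then forces $Z_\beta\in e^{i\vartheta}\R$, so $Z_\beta=0$ by genericity. Hence it decreases $|N|$ and leaves $N\ne0$. Genericity also prevents the path from reaching the node with positive mass. So the path continues until the mass is less than $m$, which is a contradiction.
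\end{proof}

\begin{prop}\label{calib}
For an admissible lift, every $\sigma(u)$-semistable object satisfies $\|F\|_u=|Z_F(u)|$.
\end{prop}
\begin{proof}
It suffices to treat stable objects. Let $\cQ$ consist of the pairs with $F$ stable and $\|F\|_u>|Z_F(u)|$, and suppose that it is not empty. Condition (1) follows from (A1) and Lemma \ref{norm}. Condition (2) holds because membership is open in $u$, and $Z_F$ is a local diffeomorphism when $\partial F\neq0$. The difference $\|F\|_u-|Z_F(u)|$ does not decrease along a descending path, since the path itself can be added to a representing chain. So $F$ can leave $\cQ$ only by becoming strictly semistable. By the triangle inequality one of its stable factors is then in $\cQ$. This is (3).

We obtain an object $F$ with $\partial F=0$ which is stable, of constant phase, on a connected set invariant under all deck transformations. For each $S$ in (A2), the objects $F$ and $T_SF$ are then stable of the same phase for a common stability condition. So the map $F\to T_SF$ in (\ref{twist}) is zero or invertible. If it is zero, $F$ is a shift of $S$, which is impossible as $\partial e\neq0$. Hence $\Hom^\bullet(S,F)=0$ for all $S$, contrary to (A3).
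\end{proof}

\subsection{The Deformation Theorem}
\begin{thm}\label{deform}
Let $\eta^t$, $t\in[0,1]$, be a smooth path of definite forms. An admissible lift for $\eta^0$ extends uniquely to a continuous family of admissible lifts for all $\eta^t$.
\end{thm}
\begin{proof}
Suppose that we have reached the time $t$. By Proposition \ref{calib} and Lemma \ref{norm}, for $|t'-t|\le\delta$ we have $|Z^{t'}_F(u)-Z^t_F(u)|\le|Z^t_F(u)|/10$ for all $u$ and all semistable $F$. Here $\delta$ depends only on $M$. By (S1) the family extends to these $t'$, for all $u$ at once. A new semistable object has old Harder-Narasimhan factors in a narrow sector, which gives (A1). The equivariance in (A2) persists by uniqueness of lifts. Near the node, $S$ cannot become strictly semistable, because its factors would be multiples of $e$ by Lemma \ref{norm}. Condition (A3) is unchanged. So Proposition \ref{calib} applies again, and finitely many steps suffice.
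\end{proof}

\begin{lem}\label{initial}
For an admissible lift there is $\epsilon>0$ such that every stable object of mass less than $\epsilon$ is a shift of the object $S$ at a nearby node.
\end{lem}
\begin{proof}
Such an object $F$ has class in $\Z e$. Move $u$ once around the node with $|Z_e|$ fixed. If $F$ became strictly semistable, its factors would also have classes in $\Z e$, and they would destabilize it at nearby points. So $F$ stays stable, and its phase increases by $2$. At the endpoint $T_SF$ is stable with the original phase. Hence $F\to T_SF$ vanishes, and $F$ is a shift of $S$.
\end{proof}

\section{Stability Conditions on a Degenerate K3 Surface}
\subsection{The Category}\label{s:cat}
Let $E=\{f=0\}\subset\mathbb P^2$ be a smooth cubic, and let $g$ be a general form of bidegree $(6,3)$ on $\mathbb P^2\times\mathbb P^1$. The double cover
\[
\bar Y=\{w^2=t_0^4f^2+t_1g\}\longrightarrow\mathbb P^2\times\mathbb P^1
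\]
has $18$ ordinary double points. They lie in the fibre $t_1=0$, which consists of two planes. Blowing up one plane gives a smooth projective Calabi-Yau threefold $Y$. Its special fibre is $Y_0=V\cup_EV'$, where $V=\mathbb P^2$ and $V'$ is a plane blown up in $18$ points of $E$. Let $\ell_1,\dots,\ell_{18}$ be the exceptional curves, and let $h$ be the class of a line. Blowing up the other plane gives the flop $Y^-$. It is isomorphic to $Y$, with the roles of $V$ and $V'$ exchanged. We define
\[
\cC=D^b_{Y_0}(Y),
\]
and define $\cC^-$ likewise. The group $K=K_0(\cC)$ is the quotient of $K_0(V)\oplus K_0(V')$ by the classes coming from $E$, so $K\cong\Z^{22}$.

Write $r,r'$ for the ranks along $V,V'$, and put $R=r+r'$. For $F$ on $V$, let $\partial F=(\rho(F),d(F))$ be the rank and degree of $F|_E$. For $F$ on $V'$, let it be minus the rank and degree of $F(E)|_E$. Riemann-Roch gives
\[
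\chi(F,G)=\rho(F)d(G)-d(F)\rho(G).
\]
The autoequivalence $\Theta=\otimes\,\cO(V)$ acts trivially on $\ker\partial$. The sheaves $\cO_V(n)$ and $\cO_{\ell_i}(k)$ are spherical.

\subsection{Geometric Stability Conditions}
Let $\xi,a\in K^*$ satisfy $\xi(pt)=1$ and $a(pt)=0$. In terms of Chern characters on the two surfaces, we write
\begin{align*}
\xi&=\ch_2-x\,h\cdot c_1+(\tfrac12x^2-y)r,& a&=\lambda(h\cdot c_1-\mu r)&&\text{on }V,\\
\xi&=\ch_2-x'\cdot c_1-y'r',& a&=H'\cdot c_1-\mu'r'&&\text{on }V'.
\end{align*}
Here $x',H'$ are real divisors, and $H'\cdot E=3\lambda$. When $\lambda>0$ and $H'$ is ample, the slope $\nu=a/R$ defines stability of pure two-dimensional sheaves supported on $Y_0$. Every pure sheaf has a filtration by stable sheaves of non-increasing slopes. Let $\cA_a$ be the heart obtained by tilting at slope $0$: its objects have $H^{-1}$ pure with slopes $\le0$, and $H^0$ with pure part of slopes $>0$.

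Fix a large constant $C_0$. Fix also a convex neighbourhood of the segment from $h$ to $h+E/3$, relatively compact in the cone $H'^2>0$. Let $\cG$ be the set of $(\xi,a)$ that satisfy the following conditions after rescaling $\xi$ by a positive number.
\begin{enumerate}
\item[(G1)] $\lambda>0$, $H'$ is ample and lies in that neighbourhood, and $|x|,|x'|,|\mu'|<C_0$.
\item[(G2)] $y>-0.22$, $|\mu-x|<0.51$ and $y'>L_0$.
\item[(G3)] If $\mu\in\Z$, then $\xi(\cO_V(\mu))<0$.
\end{enumerate}
This set is open in the subspace $a(pt)=0$. The constant $L_0$ is chosen by the next lemma. We write $|G|$ for a norm of the class of $G$ in $K/\Z pt$.

\begin{lem}\label{bog}
If $L_0$ is large, then for each $(\xi,a)\in\cG$ there are $c,C,\delta>0$ such that every stable sheaf $G$ satisfies
\begin{align}
\xi(G)&\le CR(1+\nu^2)-c|G|^2/R,\label{crude}\\
\xi(G)&\le-c\|G\|\qquad\text{if }|\nu|\le\delta.\label{sharp}
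\end{align}
\end{lem}
\begin{proof}
Suppose first that $a(G)=0$. The equation of $Y_0$ acts nilpotently on $G$, hence by zero. Let $A,A'\subset G$ be the largest subsheaves supported on $V,V'$. Put $\bar A=G/A'$ and $\bar A'=G/A$. These are torsion-free sheaves on $V$ or $V'$, and
\[
\bar A(-E)\subset A\subset\bar A,\qquad \bar A'(-E)\subset A'\subset\bar A' .
\]
The common quotient $\bar A/A=\bar A'/A'$ has rank at most $r'$ on $E$. By stability of $G$, the stable factors of $A$ have $h$-slopes $\mu_j\in[\mu-3,\mu]$, and those of $\bar A$ have $\mu_j\in[\mu,\mu+3]$. In both cases $\sum r_j|\mu_j-\mu|\le3r'$. Similarly, the $H'$-slopes of the factors of $A'$ and $\bar A'$ are within $3\lambda$ of $\mu'$.

For arbitrary $G$, apply this to $a-\nu R$. The Bogomolov inequality and the Hodge index theorem for the factors of $A$ and $\bar A'$ then give (\ref{crude}).

We claim that $\xi(G)<0$ when $a(G)=0$. Choose $M=A$ or $M=\bar A$ so that no factor has an integer slope $\mu_j\neq\mu$ with $|\mu_j-\mu|\le0.01$. Then $[G]=[M]+[M']$, with $M'=\bar A'$ or $A'$. A factor $M_j$ of $M$ satisfies
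\[
\xi(M_j)/r_j=\tfrac12(\mu_j-x)^2-y-\mathrm{disc}(M_j),\qquad \mathrm{disc}=\tfrac12\mu_j^2-\ch_2/r_j\geq0 .
\]
Unless $M_j$ is a line bundle, $\mathrm{disc}\ge\frac38$. This is clear in rank one, and in higher rank it follows from $r_j^2(1-2\,\mathrm{disc})=\chi_V(M_j,M_j)\le1$. We have $\frac12(0.52)^2+0.22<\frac38$. So by (G2) and (G3), the factors with $|\mu_j-\mu|\le0.01$ have $\xi<0$. The other factors have total rank at most $300r'$, and $\xi\le7r_j$ on each of them. Finally, Bogomolov and Hodge give $\xi(M')\le(C_1-y')r'$, where $C_1$ depends only on the bounds in (G1). So $L_0=C_1+2101$ proves the claim.

For small $|\nu|$, the claim applies to $(\xi',a-\nu R)$ for all $\xi'$ in a fixed ball around $\xi$. This gives (\ref{sharp}).
\end{proof}

The construction below follows \cite{Br2}\cite{BM}.
\begin{prop}\label{geom}
For $(\xi,a)\in\cG$, the pair $\sigma(\xi,a)=(-\xi+ia,\cA_a)$ is a stability condition, and it depends continuously on $(\xi,a)$. It is the only one with this central charge for which all skyscraper sheaves are stable of phase $1$.
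\end{prop}
\begin{proof}
An object of $\cA_a$ with $a=0$ is built from points and from shifts of stable sheaves of slope $0$. So $\xi>0$ on it, and we have a stability function.

Step 1: Harder-Narasimhan filtrations. By Lemma \ref{bog}, if the stable factors of a pure sheaf $N$ have $\sum R_j|\nu_j|$ bounded, then $\xi(N)\le C-c\|N\|$. Indeed, the factors with $|\nu_j|>\delta$ have bounded total rank and bounded slopes. Now fix $F\in\cA_a$ and let $Q$ be a quotient of it, so that $0\le a(Q)\le a(F)$. The estimate applies to $H^{-1}(Q)$. It also applies to $N=\ker(H^0(F)\to H^0(Q))$. For $N$ is a subsheaf of a fixed sheaf with $a(N)$ bounded below, and its torsion has bounded curve class and $\xi$ bounded above. Hence $\xi(Q)\ge c\|Q\|-C$. Only finitely many classes of quotients therefore have $\xi$ below a given bound, and filtrations exist by the polygon criterion of \cite{Ba}.

Step 2: the support property. Lemma \ref{bog} and the arithmetic-geometric mean inequality give, for stable sheaves,
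\begin{align}\label{lin}
c|G|\le C|a(G)|-\xi(G)/(1+|\nu|).
\end{align}
Let $F\in\cA_a$ be semistable. Its subobjects have $\xi\le|Z(F)|$, and its quotients have $-\xi\le|Z(F)|$. List the stable factors $G_j$ of $H^{-1}(F)$ in the order of the filtration, so that $|\nu_j|$ is non-decreasing. The initial segments give subobjects of $F$. Hence all partial sums of the $-\xi(G_j)$ are at most $|Z(F)|$. Summing (\ref{lin}) by parts gives $\sum|G_j|\le C|Z(F)|$. The same argument with quotients applies to the pure part of $H^0(F)$. The torsion $T$ of $H^0(F)$ has $|T|\le Ca(T)$. Thus $|F|\le C|Z(F)|$, and $\xi(F)$ bounds the remaining coordinate.

Step 3: uniqueness and continuity. Skyscrapers are simple in $\cA_a$, so they are stable. Conversely, suppose that they are all stable of phase $1$ for some stability condition. Let $F$ be any other stable object with phase in $(0,1]$. By Serre duality, $\Hom^i(F,\cO_p)=0$ for $i\notin[0,2]$. So $F$ is a complex of vector bundles in degrees $[-2,0]$, and $H^{-2}(F)$, being torsion, vanishes. The heart is therefore a tilt of the category of sheaves.

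Two tilts of one heart which carry the same stability function coincide. Indeed, an object that is torsion for one and torsion-free for the other must be zero. This proves uniqueness. Continuity follows from uniqueness and (S3).
\end{proof}
By uniqueness the construction is compatible with $\Theta$. From now on we add to $\cG$ all its translates by powers of $\Theta$.

\subsection{Comparison of the Hearts}
There are two birational contractions of $Y$ to consider. In each case a local tilting bundle defines a noetherian heart $\cH\subset\cC$ \cite{Br3}\cite{VdB}. It agrees with the category of sheaves on the complement $Y^\circ$ of the exceptional locus. Locally over the contracted variety, it consists of modules over a finite torsion-free algebra of global dimension three. Its simple objects are the skyscrapers in $Y^\circ$ and the objects listed below.
\begin{enumerate}
\item[(I)] Contract $V$. For $n\in\Z$, the bundle $\bigoplus_{j=1}^3\cO((n+j)h)$ gives a heart $\cH_n$ with simple objects
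\[
\cO_V(n)[2],\qquad\Omega^1_V(n+2)[1],\qquad\cO_V(n+1).
\]
By the Euler sequence, $T_{\cO_V(n)}$ sends them to those of $\cH_{n-1}$, shifting their order cyclically.
\item[(II)] Contract the curves $\ell_i$. For $k\in\Z^{18}$, the bundles $\cO(k_iV)\oplus\cO((k_i+1)V)$ near $\ell_i$ give a heart $\cH_k$ with simple objects $\cO_{\ell_i}(k_i)$ and $\cO_{\ell_i}(k_i-1)[1]$. There are flop equivalences $\Psi_k:\cC^-\to\cC$ which are the identity on $Y^\circ$. They send the simple objects of the heart $\cH^-_{-k-\mathbf 1}$ on $Y^-$ to those of $\cH_k$. They satisfy
\begin{align}\label{flop}
\Psi_k=T_{\cO_{\ell_i}(k_i)}\Psi_{k+\epsilon_i},\qquad\Theta\Psi_k=\Psi_{k+\mathbf 1}\Theta,
\end{align}
where $\epsilon_i$ is a basis vector and $\mathbf 1=\sum\epsilon_i$. Here $\Psi_0$ is the Bondal-Orlov functor, and the first relation defines the others. The second relation is the theorem that flop-flop is an inverse twist \cite{ADM}.
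\end{enumerate}

Let $a^0$ be a functional with $\lambda=0$ and $H'=h+E/3$ in case (I), and with $\lambda=1$ and $H'=h$ in case (II). Require that it vanish on objects supported on the exceptional locus, so that it depends only on the restriction to $Y^\circ$. It is positive on the curves that are not contracted. Choose its rank coefficients so that it is nonzero on every sheaf whose restriction to $Y^\circ$ is two-dimensional.

\begin{lem}\label{unique}
For generic $\xi$, there is at most one heart $\cB\subset\cC$ with the following properties.
\begin{enumerate}
\item $\xi>0$ on its nonzero objects.
\item It contains the simple objects of $\cH$.
\item For $F\in\cB$, we have $a^0\ge0$ on all quotients of $H^0(F)|_{Y^\circ}$, and $a^0\le0$ on all subsheaves of $H^{-2}(F)|_{Y^\circ}$.
\end{enumerate}
\end{lem}
\begin{proof}
The objects of $\cH$ all of whose quotients have $a^0\geq0$ form a torsion class. Let $\cA^0$ be the corresponding tilt of $\cH$. For $F\in\cB$ and a simple object $S$ of $\cH$, we have $\Hom^i(F,S)=0$ unless $0\le i\le3$. So $F$ is locally a complex of projective modules in degrees $[-3,0]$. Its $\cH$-cohomology in degree $-3$ is both torsion and torsion-free over the contracted variety, hence zero.

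By (3), $H^0_{\cH}(F)$ is in the torsion class. A subobject of $H^{-2}_{\cH}(F)$ in the torsion class has $a^0=0$, so it has finite length. It is then zero, because $\Hom(S,H_{\cH}^{-2}(F))=\Hom^{-2}(S,F)=0$. Thus $\cB\subset\langle\cA^0[1],\cA^0\rangle$, that is, $\cB$ is a tilt of $\cA^0$. By (1), two such tilts coincide, as in Step 3 above.
\end{proof}

An equivalence $\Phi$ acts on functionals by $\xi\mapsto\xi\circ\Phi^{-1}$.
\begin{prop}\label{glue}
Let $(\xi,a)\in\cG$, and let $\sigma'$ be a stability condition from Proposition \ref{geom} on $\cC$ or $\cC^-$. Suppose that $\Phi\sigma'$ lies over the same $\xi$. Then $\sigma(\xi,a)$ and $\Phi\sigma'$ lie on the same leaf in each of the following cases.
\begin{enumerate}
\item[(I)] $\Phi=T_{\cO_V(n)}$, and $\xi$ is positive on the simple objects of $\cH_{n-1}$. The parameter $\mu$ lies in $(n-1,n)$ for $\sigma(\xi,a)$, and in $(n,n+1)$ for $\sigma'$. For both, $x$ is within $0.51$ of the midpoint of this interval.
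\item[(II)] $\Phi=\Psi_k$, $\xi$ is positive on the simple objects of $\cH_k$, and $y>0$ on both sides. The fibres of $\cG$ on the two sides have a common functional $a^0$ in their closures.
\end{enumerate}
\end{prop}
\begin{proof}
The hypotheses are open in $\xi$. By Lemma \ref{convex}, it suffices to check that both hearts satisfy Lemma \ref{unique} for generic $\xi$. In both cases $\Phi$ is the identity on $Y^\circ$ and matches the simple objects. So it is enough to treat $\cB=\cB_{\sigma(\xi,a)}$. By (S2) we may move $a$ within its component of the fibre of $\cG$.

Property (1) is clear. We have $\cB\subset\langle\cA_a[1],\cA_a\rangle$, so $a\geq0$ on quotients of $H^0(F)$ and $a\le0$ on subsheaves of $H^{-2}(F)$. Letting $a\to a^0$ gives (3).

For (2), in case (I) we may assume that the interval is $(0,1)$. Choose $a$ such that $Na$ is integral on $K$ for some large $N$, and equals $2h\cdot c_1-r$ on $V$. This can be done by adding $(2h\cdot c_1-r)/N$ to a rational functional of type (I). Then $\Omega_V^1(2)[1]$ has phase $1$. The objects $\cO_V(1)$ and $\cO_V[1]$ of $\cA_a$ have the smallest positive value of $a$, and they receive no maps from objects of phase $1$. So they are semistable. The signs of $\xi$ now place the three simple objects in $\cB$. In case (II), choose $Na$ integral with $Na(\cO_{\ell_i})=1$, by subtracting $d/N$ from a rational functional of type (II). All the $\cO_{\ell_i}(j)$ are then semistable for the same reason, and we conclude in the same way.
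\end{proof}

\subsection{The Initial Family}
\begin{thm}\label{start}
There is a definite form which has an admissible lift to $\Stab(\cC)$.
\end{thm}
\begin{proof}
Step 1: an affine sphere. Let $\Pi=\R\rho+\R d\subset K^*$. Choose $\xi_0$ with $\xi_0(pt)=1$ and with the $\xi_0(\cO_{\ell_i})$ distinct modulo $\Z$. On the plane $P=\xi_0+\Pi$ the functions $(x,y)$ are coordinates, and $(x,y-\frac12x^2)$ are affine coordinates. The functor $\Theta$ shifts $x$ by $3$ and preserves $y$. Put
\[
s_n=(n,0),\qquad o_n=(n+\tfrac12,-\tfrac5{24}).
\]
The points of $P$ that are positive on the simple objects of $\cH_n$ form a triangle with barycentre $o_n$. The points $s_n,s_{n+1}$ are the midpoints of two of its sides. The twist $T_{\cO_V(n)}$ maps this triangle to the previous one, and the segment $s_no_n$ to $s_no_{n-1}$. We have $y\ge-\frac5{24}>-0.22$ on and above the zigzag $\cdots s_0o_0s_1o_1\cdots$.

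The vertical lines $\xi(\cO_{\ell_i}(j))=0$ cut $P$ into strips. On each strip $\xi$ is positive on the simple objects of one $\cH_k$, and $\Psi_k$ identifies the strip with a strip in a plane $P^-$ for $Y^-$. Let $(x^-,y^-)$ be the resulting continuous functions on $P$. Then $x+x^-$ is constant. By (\ref{flop}), $y+y^-$ is a periodic function of $x$ alone. It has second derivative $2$ on each strip and a concave corner at each vertical line. Subtracting a large multiple of $r'$ from $\xi_0$ makes $y+y^-$ as large as we wish and does not change $x'$. We fix $C_0$ first and then this multiple. Then $y'>L_0$ near the region $y\le y^-$, up to translation by $\Theta$, and the same holds for $Y^-$.

Let $D\subset P$ be the region between the zigzag and the equator $y=y^-$. Glue $D$ to itself by $\Theta$ and by the twists along the zigzag. The result is a disc with three nodes $s_0,s_1,s_2$. At $o_n$, three kites fit together to form the triangle. There is no monodromy on $K$ there: the functors $T_{\cO_V}T_{\cO_V(1)}T_{\cO_V(2)}$ and $\Theta$ agree on the simple objects of $\cH_2$ and on $\ker\partial$. Do the same for $Y^-$, and glue the two discs along the equator by the $\Psi_k$. We obtain a sphere $B$ with $3+18+3$ nodes; the middle ones are the points where the equator meets the vertical lines. Over $B_0$ we have a local system with fibre $K$, its quotient $\Gamma_g=\partial K$, and a tautological section $\xi$ of its dual.

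Each node has a spherical object $S$, namely $\cO_V(n)$, $\cO_{\ell_i}(j)$, or an analogue of the former on $Y^-$. Its monodromy is the twist by $S$.

Step 2: a convex potential. For a function $\varphi$ on $P$, define $\nabla\varphi\in\Pi$ by $\nabla\varphi(\gamma)=d\varphi(\chi(\gamma,\cdot))$. Thus $\nabla x=-3\rho$ and $\nabla y=d-3x\rho$. Let $a^o$ be a functional vanishing on $V$, with $H'=h+E/3$. Then $a^o+\frac\lambda3\nabla y$ has
\[
\mu=x,\qquad H'=h+\tfrac{1-\lambda}3E .
\]
The divisor $H'$ is ample for $0<\lambda<1$. For $\lambda=1$ we call this section $a^1$. It differs from its analogue on $Y^-$ by a constant multiple of $\rho$. We choose the coefficient $\mu'$ of $a^o$, and its analogue on $Y^-$, so that they agree. This choice does not depend on the multiple of $r'$ in Step 1.

Take a function $\kappa$ with $\kappa''>0$ and $-\delta<\kappa'<0$, for a small $\delta$. On $D$ put
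\[
\varphi=\tfrac13y+\kappa(y),\qquad a=a^o+\nabla\varphi,
\]
and do the same on the other disc. Then $(\xi,a)\in\cG$ away from the nodes, and $\varphi$ has positive definite Hessian. Near the equator, $a=a^1+\nabla\max(\kappa(y),\kappa(y^-))$. Across the zigzag, $y$ is the maximum of its two branches. Indeed, if $b=\xi(\cO_V)>0$, then $T_{\cO_V}$ changes $y$ by $-3b(x-\frac32b)$, and $D$ lies on the side $x\ge\frac32b$ of the segment $s_0o_0$. So the local potentials of $a$ are continuous and strongly convex on $B_0$.

Over each point of $B_0$ take the leaf through $\sigma(\xi,a)$. By Proposition \ref{glue}, the gluing equivalences match these leaves. Call a functional allowed at a point if it is the imaginary part of the central charge of a member of the leaf. By Lemma \ref{convex}, the allowed functionals form an open set with convex fibres. This set contains the values given by all subgradients of the potential.

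Step 3: the leaves near a node. At each node there is a monodromy invariant affine function $\psi$ with $\varphi\ge\psi$ nearby, and with equality only at the node. At $s_0$ we take $\psi=\varphi(s_0)-(\frac13+\kappa'(0))\,\xi(\cO_V)$. At a node $s$ on the equator, the potential relative to $a^1(s)$ satisfies
\[
\tfrac16(x-x(s))^2+\max(\kappa(y),\kappa(y^-))\ \ge\ \tfrac16(x-x(s))^2+\kappa\big(\tfrac12(y+y^-)\big).
\]
The right side is a strictly convex function of $x$, and we take a supporting line of it. Let $a_*$ be the value of $a$ given by $\psi$, let $\xi_*$ be the node, and put $Z_*=-\xi_*+ia_*$. Then $Z_*(S)=0$. We claim that in a small ball around $Z_*$:
\begin{enumerate}
\item[(a)] the sets $\pm\xi(S)>0$ lift, in the full space $\Hom(K,\C)$;
\item[(b)] the sets $\pm a(S)>0$ lift, in the subspace $Z_*+\Pi\otimes\C$.
\end{enumerate}
The lifts extend our leaves, up to the gluing equivalences.

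The sets in (b) lie in $\cG$ or in its analogue for $Y^-$. For (a), fix $\xi$ with $\xi(S)\neq0$. Within the hyperplane $a(pt)=0$, its leaf contains two opposite open cones with vertex $a_*$, truncated at a fixed radius. At $s_0$ they are $\pm a(S)>0$. They lie in one leaf by (G3) if $\xi(S)<0$, and by Proposition \ref{glue}(I) if $\xi(S)>0$. On the equator they are given by $a(\cO_{\ell_i})>0$ for all $i$, and by $a(\cO_{\ell_i})<0$ for all $i$. They lie in one leaf by Proposition \ref{glue}(II). A leaf is convex and invariant under $a\mapsto a+t\xi$, so it contains a fixed ball around $a_*$. This proves (a).

The four lifts overlap cyclically. When $Z(S)$ winds once counterclockwise, the gluing replaces $\sigma$ by $T_S\sigma$. At $s_0$ this is the passage from $x<0$ to $x>0$ through the zigzag. On the equator it is (\ref{flop}).

Step 4: smoothing. Choose $v_2$ with $\langle\partial S,v_2\rangle=1$. Consider the Ooguri-Vafa charge
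\[
Z^{OV}(\partial S)=z,\qquad Z^{OV}(v_2)=\tfrac1{2\pi i}(z\log z-z).
\]
It has the same monodromy as our node. The equation $\xi=\xi_*-\re Z^{OV}$ identifies a small $z$-disc with a neighbourhood of the node. We have $\im Z^{OV}=\nabla\varphi^{OV}$ for a strongly convex function $\varphi^{OV}$, which is continuous at the node. For small $\epsilon_1,\epsilon_2>0$, replace $\varphi$ near the node by $\max(\varphi,\psi+\epsilon_1+\epsilon_2\varphi^{OV})$, where $\varphi^{OV}(0)=0$.

The new values $a_*+\epsilon_2\im Z^{OV}$ are allowed. Where $\xi(S)\ne0$ this follows from (a). On the line $\xi(S)=0$ it follows from (b), because $a(S)$ is positive on the ray in the direction $\chi(S,\cdot)$ and negative on the opposite ray, for both potentials. Now smooth the potential outside smaller discs by Richberg's method \cite{Ri}. The gradient of a uniformly close convex function is close to the graph of the original subdifferential, so it is still allowed.

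We now have a smooth $Z=-\xi+ia$ on $B_0$. For $w=\chi(\gamma,\cdot)$ we have $dZ_\gamma(w)=i\,\mathrm{Hess}\,\varphi(w,w)$ and $\re dZ_{\gamma'}(w)=-\chi(\gamma,\gamma')$. So $\eta=dZ$ is a definite form. Sending each thimble to the class of its object $S$ defines a map $\Gamma\to K$, because the total monodromy on $K$ is trivial. It is compatible with $\partial$ and with $Z$. The classes of the objects $S$ generate $K$, and both lattices have rank $22$, so it is an isomorphism.

Each allowed value determines a unique point of its leaf. Thus $Z$ has local lifts which differ by equivalences on overlaps. They continue to a lift $\sigma$ on $\tilde B_0$.

Step 5: admissibility. Away from the nodes, (A1) follows from compactness, since it is invariant under the gluing equivalences. Near a node, choose $W_0\in\Pi$ with $W_0(S)=1$. Let $F$ be stable at a point where $\xi(S)\ne0$, and write $[F]=\gamma'+Ne$ with $N$ real and $W_0(\gamma')=0$. By (a), Lemma \ref{disc} applies with a fixed radius to all unit functionals that kill $e$. Hence $\|\gamma'\|\le C|Z_F|$. By (a) and (b), it applies to $W_0$ with radius $|Z_e|$. Hence $|N||Z_e|\le|Z_F|$. On a fundamental sector we have $\|F\|_u\le C\|\gamma'\|+|N||Z_e|$. This proves (A1) where $\xi(S)\neq0$, and the remaining points follow by (S3).

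The monodromy in (A2) was found in Step 3. On the ray where $\xi(S)=0$ and $a(S)>0$, the object $S$ is semistable by the proof of Proposition \ref{glue} and by (S2). Near the node it is therefore stable, by (A1) and Lemma \ref{norm}, and it stays stable as $u$ moves there.

For (A3), let $F$ be orthogonal to all the $\cO_V(n)$ and $\cO_{\ell_i}(j)$. Its support then misses $V$ and the curves $\ell_i$. So $\Psi_k^{-1}F$ is the same complex on $Y^-$, supported on the plane $V'$. If it is also orthogonal to all line bundles on this plane, it is zero.
\end{proof}

\subsection{The Holomorphic Families}
Let $\mathcal U$ be the connected complex manifold of triples $(g_2,g_3,u)$. Here $g_2,g_3$ are the Weierstrass coefficients of an elliptic K3 surface with $24$ nodal fibres, and $L_u$ is a smooth fibre. The coefficients determine $\Omega$.

\begin{thm}\label{main}
For every elliptic K3 surface with $24$ nodal fibres, the central charge $Z_\gamma=\int_\gamma\Omega$ has an admissible lift $\sigma:\tilde B_0\to\Stab(\cC)$. This lift is a holomorphic immersion. There is a holomorphic map $\tilde{\mathcal U}\to\Stab(\cC)$ lifting the periods, which restricts to an admissible lift over each surface.
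\end{thm}
\begin{proof}
Combine Theorem \ref{start}, Lemma \ref{conn} and Theorem \ref{deform}. The lift is a holomorphic immersion because $Z$ is one. A smooth path of Weierstrass models gives a smooth path of definite forms, once we trivialize the bases by diffeomorphisms that are holomorphic near the nodes. By Theorem \ref{deform}, the periods therefore lift along every path in $\mathcal U$ from a base point. The monodromy theorem gives the map on $\tilde{\mathcal U}$.
\end{proof}

\section{Generalized Donaldson-Thomas Invariants and Holomorphic Disc Counting}
\subsection{The Donaldson-Thomas Invariants}
Let $\mathfrak M$ be the algebraic stack of complexes on $Y$ without negative self-extensions \cite{Lie}.

\begin{lem}\label{bounded}
Let $\sigma$ be in the connected component of $\Stab(\cC)$ that contains our families. The semistable objects of a given class and phase form a bounded constructible subset of $\mathfrak M$.
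\end{lem}
\begin{proof}
Start with a point $\sigma(\xi,a)$ of this component with $a$ rational. Let $F\in\cA_a$ be semistable of a fixed class. By Step 2 of Proposition \ref{geom} and by (\ref{crude}), the stable factors of $H^{-1}(F)$ and of the pure part of $H^0(F)$ are bounded in number and have finitely many classes. They form a bounded family, by the description in Lemma \ref{bog} and \cite[Section 3.3]{HL}. The torsion of $H^0(F)$ then has finitely many classes, and $\xi$ is bounded above on its subsheaves. So it is bounded too.

Membership in $\cA_a$ is a constructible condition, since it only involves supports and slope filtrations of cohomology sheaves. Step 1 of Proposition \ref{geom} is uniform on bounded sets. So an object $F$ of a bounded set is unstable exactly when it receives a nonzero map from a semistable object of larger phase, in one of finitely many classes with smaller $a$. Constructibility follows by induction on $a$.

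Now suppose that the lemma holds for $\sigma$, and that the phases of $\sigma'$ differ from those of $\sigma$ by less than $\frac18$. The objects of a fixed class in $\cP(\phi-\frac18,\phi+\frac18)$ form a bounded constructible set. It contains the $\sigma'$-semistable objects of that class and phase $\phi$. The $\sigma'$-factors of its unstable members have phases within $\frac14$ of $\phi$, so they have smaller mass. Induction on the mass proves the lemma for $\sigma'$, and hence on the whole component.
\end{proof}

We can now apply the Hall algebra theory of Joyce and Joyce-Song \cite{Jo}\cite{JS} to the categories $\cP(I)$ for short intervals $I$, as in \cite[Section 5]{PT}. The Behrend function identities hold in every heart by \cite[Theorem 2.6]{T2}. This gives rational numbers $J_\sigma(\gamma)$, defined by Euler characteristics, and $\overline{DT}_\sigma(\gamma)$, defined with the Behrend function of $\mathfrak M$.

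The numbers $J_\sigma$ satisfy the Kontsevich-Soibelman wall-crossing formula for the bracket $[z^\gamma,z^{\gamma'}]=\chi(\gamma,\gamma')z^{\gamma+\gamma'}$. That is, the ordered product of the elements $\exp\sum J_\sigma(\gamma)z^\gamma$ over the rays of a sector is constant, as long as no semistable class crosses the boundary of the sector. The classes with $\partial\gamma=0$ are central and can be discarded. The numbers $-\overline{DT}_\sigma$ satisfy the same formula with the bracket twisted by $(-1)^{\chi(\gamma,\gamma')}$. If the only semistable object of class $N[S]$ is $S^{\oplus N}$, for a stable spherical $S$, then
\begin{align}\label{cover}
J_\sigma(N[S])=\frac{(-1)^{N-1}}{N^2},\qquad\overline{DT}_\sigma(N[S])=\frac1{N^2}.
\end{align}

\subsection{The Correspondence Theorem}
Fix an elliptic K3 surface and an admissible lift $\sigma$. We need three properties of the tropical invariants \cite[Section 3]{L1}\cite{L2}, for classes with $\partial\gamma\neq0$.
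\begin{enumerate}
\item[(T1)] If $\tilde\Omega^{trop}(\gamma;u)\ne0$, then $\gamma$ is represented by a tropical disc. In particular $\|\gamma\|_u=|Z_\gamma(u)|$.
\item[(T2)] $\tilde\Omega^{trop}(Ne;u)=(-1)^{N-1}/N^2$ when $N|Z_e(u)|$ is small.
\item[(T3)] For a generic phase they are the coefficients of a consistent scattering diagram for the bracket above, in which new rays point in the direction of increasing mass.
\end{enumerate}
We say that $u$ is on a wall of $\gamma$ if $\gamma=\gamma_1+\gamma_2$, where $\chi(\gamma_1,\gamma_2)\neq0$, the $Z_{\gamma_j}(u)$ have the same argument, and $\|\gamma_j\|_u=|Z_{\gamma_j}(u)|$. The walls lie locally in finitely many real analytic curves. By Proposition \ref{calib} and (T1), both kinds of invariants are locally constant off the walls.

\begin{thm}\label{dt}
Let $\partial\gamma\ne0$ have divisibility $n$, and let $u$ be off the walls of $\gamma$. Then
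\[
J_{\sigma(u)}(\gamma)=(-1)^{n-1}\overline{DT}_{\sigma(u)}(\gamma)=\tilde\Omega^{trop}(\gamma;u)=\tilde\Omega^{Floer}(\gamma;u).
\]
\end{thm}
\begin{proof}
The numbers $J$ satisfy the equality in (T1) by Proposition \ref{calib}. They satisfy (T2) by Lemma \ref{initial} and (\ref{cover}). The wall-crossing formula gives (T3), once we check the direction. Let $\chi(\gamma_1,\gamma_2)>0$ at a point where the two phases agree. By definiteness, the phase of $\gamma_2$ becomes larger than that of $\gamma_1$ as we move along the ray of $\gamma_1+\gamma_2$ towards larger mass. On this side extensions of $\gamma_2$ by $\gamma_1$ can be stable, and $J$ gains the term $\chi(\gamma_1,\gamma_2)J(\gamma_1)J(\gamma_2)$. This agrees with the tropical rule.

So $J$ and $\tilde\Omega^{trop}$ obey the same recursion at each point of a ray of generic phase. The outgoing coefficient of $\gamma$ is its incoming coefficient, plus a universal polynomial in the incoming coefficients of proper summands of $\gamma$ with the same phase. The polynomial is nonzero only on a discrete subset of the ray.

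Let $\cQ$ be the set of pairs $(\gamma,u)$, with $\partial\gamma\neq0$ and generic phase, for which the two incoming coefficients differ. It satisfies condition (1) of Lemma \ref{descent}, by (T1), (T2) and Lemma \ref{norm}. Condition (2) is clear, and the recursion gives (3). Since $\cQ$ contains no class with zero boundary, it is empty. Points of generic phase are dense, so $J=\tilde\Omega^{trop}$ off the walls.

Put $q(\gamma)=1$ if $\partial\gamma\equiv0\pmod2$, and $q(\gamma)=-1$ otherwise. Then $q(\gamma+\gamma')=(-1)^{\chi(\gamma,\gamma')}q(\gamma)q(\gamma')$. Hence $-q\,\overline{DT}$ satisfies the untwisted wall-crossing formula, and it satisfies (T2) by (\ref{cover}). The same argument shows that it equals $\tilde\Omega^{trop}$. The last equality is the main theorem of \cite{L2}.
\end{proof}

\begin{cor}\label{euler}
In the situation of Theorem \ref{dt}, suppose that all $\sigma(u)$-semistable objects of class $\gamma$ are stable. Then $\tilde\Omega^{Floer}(\gamma;u)$ is the topological Euler characteristic of the moduli space of $\sigma(u)$-stable complexes of class $\gamma$ and fixed phase.
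\end{cor}
\begin{proof}
In this case that Euler characteristic is $J_{\sigma(u)}(\gamma)$ by definition.
\end{proof}

\end{document}
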